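# Positivity for tensor products and restrictions of character sheaves

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $G$ be a connected reductive group defined over a finite field $\mathbf F_q$. In [L4], Lusztig asked how a tensor product of irreducible representations of $G(\mathbf F_q)$ decomposes, and he approached the question through tensor products of character sheaves. The characteristic functions $\chi_A$ of the Frobenius stable character sheaves $A$ form an orthonormal basis of the class functions on $G(\mathbf F_q)$. When the centre of $G$ is connected, this basis is, up to scalars, the nonabelian Fourier transform of the basis of irreducible characters [Sh]. One therefore wants to understand the numbers

$$|G(\mathbf F_q)|^{-1}\sum_{g\in G(\mathbf F_q)}\chi_{A_1}(g)\cdots\chi_{A_k}(g).\tag{a}$$

Character formulas express them as sums of rational functions of $q$, with much cancellation.

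We show that in good characteristic these numbers come from finite dimensional graded vector spaces. To $A_1,\dots,A_k$ we attach such a space $I=\bigoplus_{j\ge0}I_j$, with a graded automorphism $\sigma$ of finite order. For every $s\ge1$ the number (a), formed over $\mathbf F_{q^s}$, equals

$$\sum_{j\ge0}\operatorname{tr}(\sigma^s,I_j)\,q^{sj/2}.$$

In particular, *for $s$ divisible by the order of $\sigma$, it is a polynomial in $q^{s/2}$ with coefficients in $\mathbf N$*. The group $G$ has arbitrary type, the $A_i$ may be cuspidal, and no genericity is assumed.

This is the case $G\to G^k$ of a theorem which holds for every homomorphism of reductive groups (see 2.3). The same positivity therefore holds for branching multiplicities. For irreducible representations we deduce positivity, with rational coefficients, for all special principal series representations of split groups with connected centre. These include the special unipotent representations (see 2.5). Positivity fails for general unipotent representations (see 2.6).

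Hiss and Lübeck [HL] observed positivity in examples computed with unipotent characters and almost characters. For $GL_n$ it was proved in the following cases:

- for generic tuples of characters, by Hausel, Letellier and Rodriguez-Villegas [HLR1] and by Letellier [Le1];
- for unipotent characters, by Letellier [Le2];
- for split semisimple characters, by Scognamiglio [Sc].

Those proofs use quivers. They also give criteria for non-vanishing in terms of root systems, which we do not recover. For other groups there are explicit formulas for Deligne–Lusztig characters and their linear combinations, due to Reeder [R] and Nam [N], but these formulas do not exhibit positivity.

In §1 we prove a general theorem on equivariant complexes, valid in every characteristic. We push a complex forward to a torus $T$ and obtain a graded sheaf of modules over $\mathrm H^*_T(\mathrm{pt})$. We then compare the depth of its stalks with what the localization theorem says about their supports. This forces the sheaf to be an iterated extension of local systems on *closed* cosets of subtori (see 1.8), and each coset makes a positive contribution. In §2 we apply this to character sheaves.

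Several ingredients have precedents. The depth argument is modelled on those of Atiyah [A] and Duflot [Du] for the orbit filtration of a torus action; see also [AFP]. Adding a flag and then taking an isotypic part under the Weyl group is a device from [HLR2] and [JY]. The comparison of restriction with parabolic restriction by localization is used in [EM]. The sum over cosets is analogous to the cohomological integrality decompositions of [BDIKP].

*Notation.* Varieties are over an algebraic closure $\mathbf k$ of $\mathbf F_q$, of characteristic $p$. Sheaves are $\bar{\mathbf Q}_l$-sheaves, $l\ne p$. We identify $\bar{\mathbf Q}_l$ with $\mathbf C$ and take $q^{1/2}>0$. The Frobenius map is $F$. If a variety $X$ and a complex $K$ on it are defined over $\mathbf F_q$, we put $X_s=X(\mathbf F_{q^s})$ and
$$\chi_{K,s}(x)=\sum_i(-1)^i\operatorname{tr}(F^s,\mathcal H^i(K)_x)\qquad(x\in X_s).$$
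"For $s$ sufficiently divisible" means for all multiples of some $s_0\ge1$.

A reductive group $H$ may be disconnected; $H^\circ$ is its identity component. The rank of an algebraic group is the dimension of a maximal torus. We identify the bounded equivariant derived category $\mathcal D_H(X)$ with that of the stack $[X/H]$, and use [BBD] and [LO]. Compactly supported cohomology of a stack is bounded above, but in general not below. Tate twists are omitted when they play no role.

A *Kummer* local system on a torus, or on a coset of one, is a local system of rank one which becomes constant under $z\mapsto z^m$ for some $m$ prime to $p$. If it is not constant, its compactly supported cohomology vanishes. A local system is *of Kummer type* if its composition factors over $\mathbf k$ are Kummer.

## 1. Averages of equivariant complexes

**1.1.** Let $H$ be a reductive group defined over $\mathbf F_q$. The group $H^\circ$ acts on $H$ by conjugation.

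A graded vector space with an action of $F^s$ is called *even* if it vanishes in odd degrees and the eigenvalues of $F^s$ in degree $2i$ are $q^{si}$ times roots of $1$. A complex defined over $\mathbf F_q$ is called *even* if the cohomology of each of its stalks at closed points is even.

Let $Z\subset H^\circ$ be a torus and let $L$ be its centralizer in $H$, so that $L^\circ=L\cap H^\circ$. We say that $N\in\mathcal D_{L^\circ}(L)$ is

- *$Z$-monodromic* if, for some $m$ prime to $p$, each $\mathcal H^iN$ has isomorphic inverse images under the two maps $Z\times L\to L$ given by $(z,h)\mapsto z^mh$ and $(z,h)\mapsto h$;
- *$Z$-negligible* if $N\cong f_!N'$, where $f:X\to L$ is $L^\circ$-equivariant, $X$ is quasi-affine, $X^Z=\emptyset$ and $N'\in\mathcal D_{L^\circ}(X)$.

We say that $K\in\mathcal D_{H^\circ}(H)$ is *quasi-monodromic* if, for every $Z$, the restriction $K|_L$ lies in the triangulated subcategory generated by the $Z$-monodromic and the $Z$-negligible objects.

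(a) *The even quasi-monodromic complexes are stable under tensor product, and under inverse image by homomorphisms of reductive groups defined over $\mathbf F_q$.*

For evenness this is clear. A tensor product of $Z$-monodromic objects is $Z$-monodromic. By the projection formula, the tensor product of a $Z$-negligible object with any object is $Z$-negligible.

Now let $\phi:H'\to H$ be a homomorphism, let $Z'\subset H'^\circ$ be a torus, and put $Z=\phi(Z')$. Then $\phi$ maps the centralizer of $Z'$ into that of $Z$. Inverse image takes $Z$-monodromic objects to $Z'$-monodromic ones. By base change it takes $Z$-negligible objects to $Z'$-negligible ones. This proves (a).

**1.2.** For the rest of §1 we fix an even quasi-monodromic complex $K\in\mathcal D_{H^\circ}(H)$, defined over $\mathbf F_q$.

**Theorem.** *There is a finite dimensional even graded vector space $I(K)=\bigoplus_jI^j(K)$, with an action of $F$, which has the following properties.*

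(a) *For every $s\ge1$,*
$$|H^\circ_s|^{-1}\sum_{h\in H_s}\chi_{K,s}(h)=\operatorname{tr}(F^s,I(K)).$$

(b) *If $K\in{}^p\mathcal D^{\ge\dim H-e}$ as a complex on $H$, then $I^j(K)=0$ for $j<-e$.*

(c) *Suppose that $H$ is connected and that, on an $H$-stable open dense subset, $K$ is a local system $\mathcal L$ in degree $0$. Then $\dim I^0(K)$ is at least the rank of the largest constant quotient of $\mathcal L$ over $\mathbf k$.*

The space $I(K)$ is defined in 1.9. The three properties are proved in 1.9, 1.10 and 1.11.

**1.3.** Choose a closed embedding $H\subset\Gamma=GL_n$ over $\mathbf F_q$. Let $B$ and $T$ be the groups of upper triangular and of diagonal matrices, and let $W=S_n$. Let $\pi:T\to T/W$ be the quotient map and $\kappa:\Gamma\to T/W$ the characteristic polynomial. Put $S=\mathrm H^*_T(\mathrm{pt})$. A character $\lambda$ of $T$ has a Chern class $c(\lambda)\in S^2$. Set
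$$\tilde\Gamma=\{(g,\gamma B)\in\Gamma\times\Gamma/B;\ \gamma^{-1}g\gamma\in B\},\qquad \Gamma'=\{(g,t)\in\Gamma\times T;\ \kappa(g)=\pi(t)\}.$$
Let $\tau:\tilde\Gamma\to T$ send $(g,\gamma B)$ to the diagonal part of $\gamma^{-1}g\gamma$. It defines a map $\tilde\Gamma\to\Gamma'$.

Let $\mathcal J$ and $\bar{\mathcal J}$ be the direct images of the constant sheaf of $\tilde\Gamma$ on $\Gamma'$ and on $\Gamma$. The map $\tilde\Gamma\to\Gamma'$ is proper, small and birational. Hence $\mathcal J$ is the intersection cohomology complex of $\Gamma'$, and is $\Gamma\times W$-equivariant. This gives the usual action of $W$ on $\bar{\mathcal J}$, whose invariant summand is $\bar{\mathbf Q}_l$. Through the Chern classes on $\Gamma/B$, the ring $S$ acts on $\mathcal J$ and on $\bar{\mathcal J}$. We show:

(a) *For $w\in W$ and $x\in S^2$ we have $wxw^{-1}=w(x)$ in $\operatorname{Ext}^2_\Gamma(\bar{\mathcal J},\bar{\mathcal J})$.*

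Over the regular semisimple set, $[\tilde\Gamma/\Gamma]$ is $T_{rs}\times[\mathrm{pt}/T]$ with the diagonal action of $W$, and there (a) is clear. So it is enough to see that restriction to this set is injective on $\operatorname{Ext}^2$.

That group is the Borel–Moore homology in degree $-2$ of $[\tilde\Gamma\times_\Gamma\tilde\Gamma/\Gamma]$. Relative position filters this stack by closed substacks. The pieces are $[B_w/B_w]$, where $B_w=B\cap wBw^{-1}$. On each piece the restriction map is
$$\mathrm H^2(T)\oplus S^2\to\mathrm H^2(T_{rs})\oplus S^2.$$
It is injective, because the components of $T-T_{rs}$ are principal divisors. Over the regular semisimple set the pieces are open and closed. Injectivity now follows by induction along the filtration, and (a) is proved.

**1.4.** Let $\tilde H\subset\tilde\Gamma$ and $H'\subset\Gamma'$ be the inverse images of $H$. Let $\tilde K$ be the inverse image of $K$ on $\tilde H$. Using the map $\tau:[\tilde H/H^\circ]\to T$, define
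$$\mathcal M^i=R^i\tau_!\tilde K,\qquad\mathcal M=\bigoplus_i\mathcal M^i.$$
The $\mathcal M^i$ are also the direct images with compact support of $K\otimes\mathcal J$ under $[H'/H^\circ]\to T$. Thus they are $W$-equivariant sheaves on $T$, defined over $\mathbf F_q$. For $\kappa:[H/H^\circ]\to T/W$ we have
$$(\pi_*\mathcal M^i)^W=R^i\kappa_!K.\tag{a}$$
The ring $S$ acts on $\mathcal M$. Since $\pi_*$ is faithful, 1.3(a) shows that $W$ acts semilinearly.

By an *$S$-sheaf* we mean a graded sheaf $\mathcal N=\bigoplus\mathcal N^i$ on $T$, with a graded action of $S$, satisfying two conditions:

- all $\mathcal N^i$ are constructible for one stratification;
- for each geometric point $t$, the *dual stalk* $N_t=\bigoplus_i(\mathcal N^i_t)^*$ is a finitely generated $S$-module.

The functor $\mathcal N\mapsto N_t$ is contravariant and exact.

Let $X$ be a $T$-variety, $f:X\to T$ a $T$-invariant map, and $N\in\mathcal D_T(X)$. Write $\mathcal M(X,N)$ for the sum of the direct images with compact support of $N$ under $[X/T]\to T$. There is a spectral sequence
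$$\mathrm H^a_c([\mathrm{pt}/T])\otimes R^bf_!N\ \Rightarrow\ \mathcal M^{a+b}(X,N),\tag{b}$$
so $\mathcal M(X,N)$ is an $S$-sheaf.

Our sheaf $\mathcal M$ is of this form. Put
$$Y=H^\circ\backslash\{(h,\gamma)\in H\times\Gamma;\ \gamma^{-1}h\gamma\in B\},$$
where $x\in H^\circ$ acts by $(h,\gamma)\mapsto(xhx^{-1},x\gamma)$. This is a closed subvariety of $B\times(H^\circ\backslash\Gamma)$. The group $B$ acts by right multiplication on $\gamma$, and $[Y/B]=[\tilde H/H^\circ]$. The map $[Y/T]\to[Y/B]$ is an affine space bundle. Hence $\mathcal M=\mathcal M(Y,K_Y)$ up to shift and twist, where $K_Y$ is the inverse image of $K$.

**1.5.** Depth will be taken at the ideal of elements of positive degree; the zero module has infinite depth. We show:

(a) *The stalk of $\mathcal M$ at any closed point is even.*

(b) *If $C\subset T$ is closed and irreducible, with geometric generic point $\eta$, then $\operatorname{depth}_SM_\eta\ge\dim C$.*

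The group $H$ has finitely many strata [L3, 3.12]; see also [L4, 2.1]. Hence there are finitely many pairs $(h_j,Z_j)$, with $h_j\in H$ and $Z_j\subset H^\circ$ a torus commuting with $h_j$, such that every element of $H$ is $H^\circ$-conjugate into some $h_jZ_j$. By triangularizing $h_j$ and $Z_j$ simultaneously, we see that $\kappa$ has finite fibres on $h_jZ_j$. It follows that each fibre of $\kappa$ on $H$ is a finite union of $H^\circ$-orbits. It also follows that the elements whose centralizer has rank $<d$ are mapped by $\kappa$ into a set of dimension $<d$.

Let $t\in T$ be a closed point, and put $H_t=H\cap\kappa^{-1}(\pi(t))$. Then
$$\mathcal M_t=\mathrm H^*_c([H_t/H^\circ],K'),\qquad K'=(K\otimes\mathcal J)|_{H_t\times\{t\}}.$$
A stalk of $\mathcal J$ is the cohomology of a product of Springer fibres of general linear groups. These are paved by affine spaces [Sp], so $K'$ is even.

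Consider the orbit of $h\in H_t$, with stabilizer $D\subset H^\circ$. Its contribution is computed by a spectral sequence with terms $\mathrm H^a_c([\mathrm{pt}/D],\mathcal H^b(K')_h)$. Up to an even shift and the corresponding twist, the sum of these terms over $a$ is dual to
$$\big(\mathrm H^*_{D^\circ}(\mathrm{pt})\otimes\mathcal H^b(K')_h^*\big)^{D/D^\circ}.\tag{c}$$
All terms are even. So this spectral sequence degenerates, and so does the one for the filtration of $H_t$ by orbits. This proves (a).

It also shows that $M_t$, as a module over $S^W=\mathrm H^*_\Gamma(\mathrm{pt})$, is an iterated extension of modules (c). Now $\mathrm H^*_{D^\circ}(\mathrm{pt})$ is a polynomial ring in $\operatorname{rank}D$ variables, finite over $S^W$. The module (c) is an $S^W$-direct summand of a free module over this ring, so it has depth at least $\operatorname{rank}D$.

For a general closed point $t\in C$ we have $M_t\cong M_\eta$, and all the stabilizers $D$ have rank at least $\dim C$. Depth over $S$ equals depth over $S^W$, so (b) follows.

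**1.6.** Let $Z\subset T$ be a subtorus. We use three objects attached to it:

- the prime ideal $\mathfrak p_Z\subset S$ generated by the $c(\lambda)$ with $\lambda|_Z=1$;
- the multiplicative set $\Sigma_Z$ generated by the $c(\lambda)$ with $\lambda|_Z\ne1$;
- the span $V_Z\subset S^2$ of the $c(\lambda)$ with $\lambda$ orthogonal to all characters trivial on $Z$, for the standard inner product on $\mathbf Z^n$.

Thus $\operatorname{Sym}(V_Z)\cong S/\mathfrak p_Z=\mathrm H^*_Z(\mathrm{pt})$, and $wV_Z=V_{wZ}$ for $w\in W$.

An $S$-sheaf $\mathcal N$ is called *$Z$-admissible* if the following hold for every coset $C$ of $Z$, with geometric generic point $\eta$.

(i) For each closed point $t\in C$, the maps $N_\eta\to N_t$ dual to specialization become isomorphisms after inverting $\Sigma_Z$.

(ii) Every composition factor of $\Sigma_Z^{-1}N_\eta$, as a representation of the Galois group of $\mathbf k(C)$, comes from a Kummer local system on $C$.

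The representation in (ii) is a union of finite dimensional ones. We call $\mathcal N$ *admissible* if it is $Z$-admissible for every $Z$.

An $S$-sheaf killed by an element of $\Sigma_Z$ is $Z$-admissible. So is an $S$-sheaf whose components restrict to local systems of Kummer type on all cosets of $Z$. If two of the three $S$-sheaves in a short or long exact sequence are $Z$-admissible, then so is the third, by exactness of localization and the five lemma.

**1.7.** We show:

(a) *$\mathcal M$ is admissible.*

Fix $Z\subset T$. We first recall the localization theorem, in the following form.

(b) *If $X^Z=\emptyset$, then $\mathcal M(X,N)$ is killed by an element of $\Sigma_Z$.*

Indeed, $X$ can be stratified by $T$-stable pieces, each carrying an invertible function of some weight $\lambda$ with $\lambda|_Z\ne1$. On such a piece $c(\lambda)=0$.

By (b) it suffices to treat $\mathcal M(Y^Z,K_Y)$. Let $\Gamma^Z$ be the centralizer of $Z$ in $\Gamma$. Taking $Z$-invariants is exact, so a comparison of tangent spaces shows that the orbits of $\Gamma^Z$ on $(H^\circ\backslash\Gamma)^Z$ are open. They are therefore closed and finite in number.

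Consider the orbit of $H^\circ\gamma_0$. Put $Z_1=\gamma_0Z\gamma_0^{-1}\subset H^\circ$, and let $L$ be the centralizer of $Z_1$ in $H$. The part of $Y^Z$ above this orbit is
$$Y_1=L^\circ\backslash\hat Y_1,\qquad\hat Y_1=\{(h,\gamma)\in L\times\gamma_0\Gamma^Z;\ \gamma^{-1}h\gamma\in B\}.$$
The map $[Y_1/T]\to[H/H^\circ]$ factors through $[L/L^\circ]$. For $N\in\mathcal D_{L^\circ}(L)$, let $N_1$ be its inverse image on $[Y_1/T]$. Since $K$ is quasi-monodromic, it is enough to prove that $\mathcal M(Y_1,N_1)$ is $Z$-admissible when $N$ is $Z_1$-negligible or $Z_1$-monodromic.

In the first case $N$ is a direct image from a quasi-affine variety $X$ with $X^{Z_1}=\emptyset$. Then $N_1$ is a direct image from the $T$-variety $L^\circ\backslash(X\times_L\hat Y_1)$. If $Z$ fixed the class of $(x,h,\gamma)$, then $\gamma Z\gamma^{-1}=Z_1$ would fix $x$. So there are no fixed points, and (b) applies.

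In the second case, let $Z$ act on $Y_1$ by the *translations* $(h,\gamma)\mapsto(\gamma_0z\gamma_0^{-1}h,\gamma)$. The map $Y_1\to T$ commutes with translation by $Z$. Each $\mathcal H^iN_1$ has isomorphic inverse images under $(z,y)\mapsto z^my$ and $(z,y)\mapsto y$. This holds on $\hat Y_1$ by hypothesis, and it descends because $\hat Y_1\to Y_1$ is smooth with connected fibres.

By base change, the direct images with compact support of $\mathcal H^iN_1$ on $T$ have the same property. Hence they restrict to local systems of Kummer type on each coset of $Z$. Such local systems are stable under kernels, cokernels and extensions. By 1.4(b), the components of $\mathcal M(Y_1,N_1)$ restrict to local systems of Kummer type as well. This proves (a).

**1.8.** Let $\mathcal M_{\le d}$ be the largest graded subsheaf of $\mathcal M$ supported in dimension $\le d$. It is stable under $S$, $W$ and $F$. The following is the main step.

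**Proposition.** *We have $\mathcal M_{\le d}/\mathcal M_{\le d-1}=\bigoplus_C\mathcal P_C$, where $C$ runs over finitely many cosets of $d$-dimensional subtori. If $C$ is a coset of $Z$, then:*

(a) *each $\mathcal P_C^i$ is a local system of Kummer type on the whole of $C$, extended by zero;*

(b) *the dual stalks of $\mathcal P_C$ on $C$ are Cohen–Macaulay $S$-modules whose only associated prime is $\mathfrak p_Z$. In particular they are free of finite rank over $\operatorname{Sym}(V_Z)$.*

We first note that an $S$-sheaf $\mathcal P_C$ satisfying (a) and (b) is admissible. If $Z'\subset Z$, it is $Z'$-admissible by (a). If $Z'\not\subset Z$, choose $\lambda$ trivial on $Z$ but not on $Z'$. By (b), a power of $c(\lambda)\in\Sigma_{Z'}$ kills $\mathcal P_C$.

We construct the filtration by descending induction on $d$. Suppose we have an $S$-subsheaf $\mathcal N\subset\mathcal M$, supported in dimension $\le d$, such that $\mathcal M/\mathcal N$ is an iterated extension of sheaves $\mathcal P_{C'}$ as above with $\dim C'>d$. For $d=n$ take $\mathcal N=\mathcal M$. A local system on $C'$ has no nonzero subsheaf with smaller support, so $\mathcal N=\mathcal M_{\le d}$. By 1.7(a) and the previous paragraph, $\mathcal N$ is admissible.

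Let $C$ be a $d$-dimensional irreducible component of the closure of the support of $\mathcal N$. Let $\eta$ be its geometric generic point and put $P=N_\eta\ne0$. There is an exact sequence
$$0\to P'\to M_\eta\to P\to0,$$
where $P'$ is the dual stalk of $\mathcal M/\mathcal N$. By induction $\operatorname{depth}P'\ge d+1$, and by 1.5(b) $\operatorname{depth}M_\eta\ge d$. Hence
$$\operatorname{depth}P\ge d.\tag{c}$$

Let $\mathfrak p$ be an associated prime of $P$. The characters $\lambda$ with $c(\lambda)\in\mathfrak p$ form a saturated subgroup, which is the annihilator of a subtorus $Z$. Thus $\mathfrak p\supset\mathfrak p_Z$ and $\mathfrak p\cap\Sigma_Z=\emptyset$. By (c),
$$\dim Z\ge\dim S/\mathfrak p\ge d.\tag{d}$$

Let $j:C^0\to C$ be the inclusion of an open dense subset on which all $\mathcal N^i$ are local systems. For $t\in C^0$ we have $\Sigma_Z^{-1}N_t\cong\Sigma_Z^{-1}P\ne0$. By 1.6(i), the whole coset $tZ$ lies in the support of $\mathcal N$. The closure of $C^0Z$ is irreducible and contains the component $C$, so it equals $C$.

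Together with (d), this shows that $\dim Z=d$, that $C$ is a coset of $Z$, and that $\mathfrak p=\mathfrak p_Z$. Since $C$ determines $Z$, this is the only associated prime of $P$. By (c), $P$ is Cohen–Macaulay. Moreover $P\to\Sigma_Z^{-1}P$ is injective.

Now let $t$ be any closed point of $C$. By 1.6(i) and this injectivity, $P\to N_t$ is injective. So the specialization map $\mathcal N^i_t\to\mathcal N^i_\eta$ is surjective. It factors through the invariants of the local monodromy at $t$, and therefore this monodromy is trivial. It follows that
$$\mathcal P^i_C:=j_*(\mathcal N^i|_{C^0})$$
is a local system on $C$, and that $\mathcal N\to\mathcal P_C$ is surjective. (Here $j_*$ is not derived.) By 1.6(ii) and the injectivity of $P\to\Sigma_Z^{-1}P$, this local system is of Kummer type. Thus $\mathcal P_C$ satisfies (a) and (b).

It remains to check that $\mathcal N\to\bigoplus_C\mathcal P_C$ is surjective, the sum being over all $d$-dimensional components. On dual stalks at $t$ we obtain a map $\bigoplus_{C\ni t}P_{C,t}\to N_t$ which is injective on each summand. Distinct cosets through $t$ belong to distinct tori $Z$, and the corresponding primes $\mathfrak p_Z$ are pairwise incomparable. A nonzero kernel would have one of these as an associated prime. But localization at that prime leaves only one summand, on which the map is injective. So the kernel is zero.

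Finally, the kernel of $\mathcal N\to\bigoplus_C\mathcal P_C$ is an $S$-sheaf supported in dimension $\le d-1$. This completes the induction.

**1.9. Proof of 1.2(a).** Let $\mathcal C$ be the finite set of all cosets occurring in 1.8. For $C\in\mathcal C$, a coset of $Z$, let $\mathcal E_C\subset\mathcal P_C$ be the subsheaf killed by $V_Z$. If $P$ is a dual stalk of $\mathcal P_C$, the corresponding dual stalk of $\mathcal E_C$ is $P/V_ZP$. So $\mathcal E_C$ is a graded local system of finite total rank. Both $W$ and $F$ permute the $\mathcal P_C$ and the $\mathcal E_C$. We define
$$I^j(K)=\Big(\bigoplus_{C\in\mathcal C}\mathrm H^0\big(C,\mathcal E_C^{\,j-2\dim C}\big)(-\dim C)\Big)^W.\tag{a}$$
The space $I(K)$ is finite dimensional, and it is even by 1.5(a).

By 1.5(a) the local systems $\mathcal P^i_C$ are pointwise pure. Hence they are semisimple over $\mathbf k$ [De, 3.4.1]. So $\mathcal P^i_C$ and $\mathcal E^i_C$ are direct sums of Kummer local systems.

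Apply the trace formula for stacks [Be], [Su] to the fibres of $\kappa$, and use 1.4(a) and 1.8. This gives
$$|H^\circ_s|^{-1}\sum_{h\in H_s}\chi_{K,s}(h)=|W|^{-1}\sum_{\psi\in WF^s}\ \sum_{C\in\mathcal C;\ \psi C=C}\ \sum_{t\in C^\psi}\operatorname{tr}(\psi,\mathcal P_{C,t}).\tag{b}$$
There are no signs, and the series converge absolutely, by 1.5(a) and the finite generation of the $M_t$.

Fix $\psi$ and a $\psi$-stable $C\in\mathcal C$, a coset of a torus $Z$ of dimension $d$. Then $\psi$ is the Frobenius map of an $\mathbf F_{q^s}$-structure on $C$ and on $Z$. Its eigenvalues on $V_Z$ are $q^s\zeta_1,\dots,q^s\zeta_d$, where the $\zeta_i$ are roots of $1$, and
$$|C^\psi|=|Z^\psi|=\prod_i(q^s-\zeta_i^{-1}).$$
By the freeness in 1.8(b),
$$\operatorname{tr}(\psi,\mathcal P_{C,t})=\frac{\operatorname{tr}(\psi,\mathcal E_{C,t})}{\prod_i(1-q^{-s}\zeta_i^{-1})}=\frac{q^{sd}}{|C^\psi|}\operatorname{tr}(\psi,\mathcal E_{C,t}).$$
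The nonconstant Kummer summands of $\mathcal E_C$ have no compactly supported cohomology, so they contribute $0$ to the sum over $t$. Therefore
$$\sum_{t\in C^\psi}\operatorname{tr}(\psi,\mathcal P_{C,t})=q^{sd}\operatorname{tr}\big(\psi,\mathrm H^0(C,\mathcal E_C)\big).$$
Substituting this in (b), we obtain 1.2(a).

**1.10. Proof of 1.2(b).** Let $C\in\mathcal C$ be a coset of a torus $Z$ of dimension $d$. We must show that $\mathcal E_C^i=0$ for $i<-e-2d$.

Choose characters $\lambda_1,\dots,\lambda_d$ such that the $x_i=c(\lambda_i)$ form a basis of $V_Z$. They define a homomorphism $\lambda:T\to\mathbf G_m^d$. Choose $y\in\mathbf G_m^d$ outside all those sets $\lambda(C')$, $C'\in\mathcal C$, which are proper subsets, and put $T_y=\lambda^{-1}(y)$. Then $C$ meets $T_y$. If $C'\in\mathcal C$ meets $T_y$, then $\dim C'\ge d$, and $C'\cap T_y$ is a finite union of cosets of a torus of dimension $\dim C'-d$.

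Every composition factor of a $\mathcal P^i_{C'}$ occurs in $\mathcal E_{C'}$, so only finitely many occur. We can therefore choose a Kummer local system $\mathcal L'$ on $T$ with the following property: whenever $\dim C'>d$, the sheaf $\mathcal P_{C'}\otimes\mathcal L'$ has no constant composition factor on any component of $C'\cap T_y$.

Let $\tilde H_y$ and $H'_y$ be the inverse images of $T_y$ in $\tilde H$ and $H'$. By 1.8,
$$E:=\mathrm H_c^*([\tilde H_y/H^\circ],\tilde K\otimes\mathcal L')\cong\bigoplus_{\dim C'=d}\ \bigoplus_{t\in C'\cap T_y}\mathcal P_{C',t}$$
as graded $S$-modules. For each $C'$ which contributes, $\lambda|_{C'}$ is finite. So by 1.8(b), $x_1,\dots,x_d$ is a regular sequence on the graded dual of $E$.

The subspace $E_0\subset E$ killed by all $x_i$ is finite dimensional and contains a stalk of $\mathcal E_C$. Let $m$ be its lowest degree. It is enough to prove that $m\ge-e-2d$.

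Let $\hat H\to\tilde H_y$ be the $H^\circ$-equivariant $\mathbf G_m^d$-torsor defined by $\lambda$, and let $\hat K$ be the inverse image of $\tilde K\otimes\mathcal L'$. The Gysin sequences for $x_1,\dots,x_d$ give
$$\mathrm H^i_c([\hat H/H^\circ],\hat K)=E_0^{\,i-2d}.$$
Since $H^\circ$ is reductive, the lowest degree of $\mathrm H^*_c(H^\circ)$ is $\dim H$. The lowest term of the Leray spectral sequence of $\hat H\to[\hat H/H^\circ]$ survives. Hence
$$\mathrm H_c^{\,m+2d+\dim H}(\hat H,\hat K)\ne0.\tag{a}$$

We now use the following standard fact.

(b) *Restriction to a closed subvariety locally defined by $r$ equations takes ${}^p\mathcal D^{\ge a}$ into ${}^p\mathcal D^{\ge a-r}$.*

Apply (b) to $K\boxtimes\bar{\mathcal J}$ and the graph of $H\to\Gamma$. Since $\bar{\mathcal J}[\dim\Gamma]$ is perverse, we get $K\otimes\bar{\mathcal J}\in{}^p\mathcal D^{\ge\dim H-e}$. The map $H'\to H$ is finite, so the same bound holds for $K\otimes\mathcal J$ on $H'$. By (b) again, the restriction of $K\otimes\mathcal J\otimes\mathcal L'$ to the affine variety $H'_y$ lies in ${}^p\mathcal D^{\ge\dim H-e-d}$.

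By Artin's vanishing theorem [BBD, 4.1], $\mathrm H^i_c(\tilde H_y,\tilde K\otimes\mathcal L')=0$ for $i<\dim H-e-d$. Since $\mathrm H^*_c(\mathbf G_m^d)$ starts in degree $d$, we get $\mathrm H^i_c(\hat H,\hat K)=0$ for $i<\dim H-e$. Comparison with (a) gives $m\ge-e-2d$, as required.

**1.11. Proof of 1.2(c).** Let $r$ be the rank of $H$. Then $\kappa(H)$ is irreducible of dimension $r$, and $\mathcal M=\mathcal M_{\le r}$. Choose an open dense $\Omega\subset\kappa(H)$ such that its inverse image $H_\Omega$ in $H$ consists of regular semisimple elements and $K=\mathcal L$ on $H_\Omega$.

The fibres of $[H_\Omega/H]\to\Omega$ have dimension $-r$. So $R^i\kappa_!K$ vanishes on $\Omega$ for $i>-2r$. Using 1.4(a) and the semisimplicity in 1.9, we obtain
$$\mathrm H^0_c([H_\Omega/H],\mathcal L)=\mathrm H^{2r}_c(\Omega,R^{-2r}\kappa_!K)\cong\Big(\bigoplus_{\dim C=r}\mathrm H^0(C,\mathcal P_C^{-2r})\Big)^W.$$
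The left hand side is the space of coinvariants of $\mathcal L$. It therefore suffices to show that every element $(f_C)$ of the right hand side has $f_C\in\mathrm H^0(C,\mathcal E_C^{-2r})$.

Let $C$ be a coset of $Z$, let $x\in V_Z$, and let $t\in C$ be general. The stabilizer $W_t$ fixes $C$ pointwise, hence it fixes $x$. So the value of $xf_C$ at $t$ lies in
$$(\mathcal M_t^{2-2r})^{W_t}=(R^{2-2r}\kappa_!K)_{\pi(t)}=0.$$
Thus $xf_C=0$. This completes the proof of Theorem 1.2.

## 2. Tensor products and restrictions

**2.1.** In this section $G$ is a connected reductive group defined over $\mathbf F_q$, and *$p$ is a good prime for $G$*.

Let $A$ be a character sheaf on $G$ with $F^*A\cong A$. Let $d_A$ and $d'_A$ be the dimension and the codimension of its support. Put $K_A=A[-d_A]$. By [L1, V, 25.1] we can give $K_A$ an $\mathbf F_q$-structure whose Frobenius eigenvalues at general points of the support are roots of $1$. Such a structure is unique up to a root of $1$. We set
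$$\chi_{A,s}=q^{sd'_A/2}\chi_{K_A,s}.$$
Up to the sign $(-1)^{d_A}$, this is Lusztig's normalized characteristic function. The functions attached in this way to the $F^s$-stable character sheaves form an orthonormal basis of the class functions on $G_s$ [L1, V, §25].

We shall use the following result of Lusztig on the stalks of $A$.

(a) *$K_A$ is even.*

We indicate where this is found in [L1]. We may enlarge $\mathbf F_q$. By [L1, I, 4.4; II, 8.2], $K_A$ is a direct summand of an intersection cohomology complex induced from a cuspidal local system of a Levi subgroup, on whose stalks Frobenius has finite order.

Let $g\in G$ be semisimple, and pull this induced complex back by $u\mapsto gu$ to the unipotent variety of $Z_G(g)^\circ$. By [L1, II, 8.8] the result is a direct sum of restrictions of complexes of the same kind for $Z_G(g)^\circ$, compatibly with Frobenius. The prime $p$ is good for $Z_G(g)^\circ$. The vanishing of these restrictions in odd degrees, and their Frobenius eigenvalues, are given by [L1, V, 24.2–24.8].

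**2.2.** We show:

(a) *$K_A$ is quasi-monodromic.*

Let $Z\subset G$ be a torus. Its centralizer $L$ is a Levi subgroup of a parabolic subgroup $Q$. Let $f:Q\to L$ be the projection. In $\mathcal D_L(L)$ we have a distinguished triangle
$$f_!(A|_{Q-L})\to f_!(A|_Q)\to A|_L\to.$$
The first term is $Z$-negligible, since $Q-L$ is quasi-affine and has no point fixed by $Z$.

The second term is the parabolic restriction of $A$. The composition factors of its perverse cohomology sheaves are character sheaves on $L$ [L1, I, 3.9]. Each of these is equivariant for the action $z:h\mapsto z^mh$ of the connected centre of $L$, for some $m$ prime to $p$ [L1, I, 2.18]. So each is $Z$-monodromic, and (a) follows.

**2.3.** We can now prove the main result.

**Theorem.** *Let $H$ be any reductive group over $\mathbf F_q$, let $\phi:H\to G$ be a homomorphism defined over $\mathbf F_q$, and let $A$ be an $F$-stable character sheaf on $G$. There are a finite dimensional graded vector space $I=\bigoplus_{j\ge0}I_j$ and a graded automorphism $\sigma$ of $I$ of finite order such that, for all $s\ge1$,*
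$$|H^\circ_s|^{-1}\sum_{h\in H_s}\chi_{A,s}(\phi(h))=\sum_{j\ge0}\operatorname{tr}(\sigma^s,I_j)\,q^{sj/2}.\tag{a}$$
*We have $I_j=0$ unless $j\equiv d'_A\pmod 2$. In particular, for $s$ sufficiently divisible the left hand side is $\Pi_{\phi,A}(q^{s/2})$, where*
$$\Pi_{\phi,A}(v)=\sum_j\dim I_j\,v^j\in\mathbf N[v].$$

Put $K=\phi^*K_A$. By 2.1(a), 2.2(a) and 1.1(a), it is even and quasi-monodromic. Factor $\phi$ as its graph $H\to H\times G$ followed by the projection. Since $K_A\in{}^p\mathcal D^{\ge d_A}$, 1.10(b) gives
$$K\in{}^p\mathcal D^{\ge d_A+\dim H-\dim G}={}^p\mathcal D^{\ge\dim H-d'_A}.$$
Let $I_j=I^{j-d'_A}(K)$. By 1.2(b) this is zero for $j<0$. On $I^i(K)$, let $\sigma$ be the semisimple part of $q^{-i/2}F$. Since $I(K)$ is even, $\sigma$ has finite order and the parity condition holds. Now (a) is 1.2(a). The theorem is proved.

The assumption on $p$ entered only through the results quoted in 2.1. No assumption on $p$ is made for $H$.

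**2.4.** Let $A_1,\dots,A_k$ be $F$-stable character sheaves on $G$. Apply 2.3 to the diagonal map $G\to G^k$ and the character sheaf $A_1\boxtimes\dots\boxtimes A_k$. We obtain the statement in the Introduction, and in particular the following.

**Corollary.** *There is a polynomial $\Pi_{A_1,\dots,A_k}\in\mathbf N[v]$ such that, for $s$ sufficiently divisible,*
$$|G_s|^{-1}\sum_{g\in G_s}\chi_{A_1,s}(g)\cdots\chi_{A_k,s}(g)=\Pi_{A_1,\dots,A_k}(q^{s/2}).$$

With a suitable normalization, the complex conjugate of $\chi_{A,s}$ is the function attached to the Verdier dual of $A$. Hence, for every $s$, all structure constants of the ring of class functions on $G_s$ in the basis of 2.1 have the form 2.3(a).

Now suppose that $H$ is connected and that $p$ is good for $H$. Applying 2.3 to $H\to H\times G$, we see that the same holds for the coefficients of $\chi_{A,s}\circ\phi$ in the corresponding basis for $H_s$.

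Let $\mathbf W$ be the Weyl group of $G$, and assume that $F$ acts trivially on it. An irreducible representation $E$ of $\mathbf W$ defines a local system on the regular semisimple set, and hence a character sheaf $A_E$ with support $G$. From 1.2(c) we obtain
$$\Pi_{A_{E_1},\dots,A_{E_k}}(0)\ \ge\ \dim(E_1\otimes\dots\otimes E_k)^{\mathbf W}.\tag{a}$$
For $GL_n$ this inequality is due to Letellier [Le2].

**2.5. Special representations.** In this subsection $G$ is split and has connected centre. Let $\theta$ be a character of the group of $\mathbf F_q$-points of a split maximal torus. Its stabilizer $\mathbf W_\theta$ in $\mathbf W$ is a Weyl group.

Composing $\theta$ with the norm map and inducing from a Borel subgroup, we obtain a principal series representation of $G_s$. Its irreducible constituents $\rho_{\theta,E,s}$ are indexed by the irreducible representations $E$ of $\mathbf W_\theta$. We call $\rho_{\theta,E,s}$ *special* if $E$ is special in the sense of [L2, §4]. For $\theta=1$ these are the special unipotent representations. For $GL_n$ every $E$ is special.

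**Theorem.** *Let $\phi:H\to G$ be as in 2.3, with $H$ connected, and let $E$ be special. There is a polynomial $\Pi$ with non-negative rational coefficients such that, for $s$ sufficiently divisible,*
$$\dim\rho_{\theta,E,s}^{\ \phi(H_s)}=\Pi(q^{s/2}).$$
*In particular, this holds for the dimension of the $G_s$-invariants in any tensor product $\rho_{\theta_1,E_1,s}\otimes\dots\otimes\rho_{\theta_k,E_k,s}$ of special representations.*

We use two known results. The first is Lusztig's formula [L1, III, 14.14], combined with [L1, V, 23.1]. After enlarging $\mathbf F_q$, it gives for $s$ sufficiently divisible
$$\operatorname{tr}(g,\rho_{\theta,E,s})=\sum_A\{m_A,m_E\}\,\xi_A^s\,\chi_{A,s}(g).\tag{a}$$
Here $A$ runs over the finite set of character sheaves attached to the Kummer local system of $\theta$. The number $\xi_A$ has absolute value $1$ and does not depend on $s$. The bracket is the nonabelian Fourier pairing of the parameters of $A$ and $E$; it is zero unless they belong to the same family.

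If $E$ is special, then $m_E=(1,1)$. For a parameter $(x,\varsigma)$ in the same family we have $\{(x,\varsigma),(1,1)\}=\dim\varsigma/|Z(x)|$, where $Z(x)$ is the centralizer of $x$ in the finite group of the family. So all brackets in (a) are non-negative rational numbers.

The second is Shoji's theorem [Sh]. It gives $\zeta\chi_{A,s}=R$, where $|\zeta|=1$ and $R$ is an almost character of $G_s$. The Fourier matrices of Weyl groups are real, so $R$ is a real linear combination of irreducible characters. Thus $R(g^{-1})=\overline{R(g)}$. We show:

(b) *If $\{m_A,m_E\}\ne0$, then $\xi_A$ is a root of $1$.*

Fix $g\in G$ at which $A$ has a nonzero stalk. By 2.1(a), for $s$ sufficiently divisible we have $\chi_{A,s}(g)>0$ and $\chi_{A,s}(g^{-1})\ge0$. The equality
$$\zeta\chi_{A,s}(g^{-1})=\bar\zeta\chi_{A,s}(g)$$
then forces $\zeta=\pm1$. So the inner product of the character of $\rho_{\theta,E,s}$ with $\chi_{A,s}$ is real. By (a) and orthonormality, this inner product is $\{m_A,m_E\}\xi_A^s$. Hence $\xi_A^s=\pm1$, which proves (b).

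By (a), (b) and 2.3, the theorem holds with
$$\Pi=\sum_A\{m_A,m_E\}\,\Pi_{\phi,A}.$$
Its last assertion is the case of the diagonal map $G\to G^k$.

**2.6.** Theorem 2.5 does not extend to all unipotent representations. Let $q$ be odd, and let $\rho$ be the cuspidal unipotent representation of $Sp_4(\mathbf F_q)$. It has degree $q(q-1)^2/2$ and is trivial on the centre. Its character values at noncentral elements are $O(q^2)$ [Sr]. For $k\ge12$, the space of invariants in $\rho^{\otimes k}$ therefore has dimension
$$2^{1-k}q^{3k-10}\big(1-2kq^{-1}+O(q^{-2})\big).$$
No polynomial in $q^{1/2}$ with non-negative coefficients takes these values for infinitely many $q$. Thus positivity for the whole basis holds for character sheaves, and is lost under the Fourier transform.

**2.7. Example.** We return to $G=PGL_2$, the example of [L4]. Let $A_1,\dots,A_k$ be induced from Kummer local systems $\mathcal L_1,\dots,\mathcal L_k$ with nonconstant squares. Let $2\nu$ be the number of choices of signs for which $\mathcal L_1^{\pm1}\otimes\dots\otimes\mathcal L_k^{\pm1}$ is constant. The character table gives
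$$\Pi_{A_1,\dots,A_k}(v)=\nu+\sum_{j=2}^{k-1}\binom{k-1}{j}\big(1+v^2+\dots+v^{2j-4}\big).$$
The term $\nu$ is the one detected by 1.2(c).

Now take $k=3$ and $s=1$. Normalize $\chi_{A_i,1}$ to be a Deligne–Lusztig character $R_{T_i}(\theta_i)$. Put $\epsilon_i=1$ if $T_i$ is split and $\epsilon_i=-1$ otherwise, so that $\rho_i=\epsilon_iR_{T_i}(\theta_i)$ is irreducible. Here $\dim I=\nu+1$, and the trace of $\sigma$ is $\nu+\epsilon_1\epsilon_2\epsilon_3$. So $\rho_3$ occurs in $\rho_1\otimes\rho_2$ with multiplicity
$$1+\epsilon_1\epsilon_2\epsilon_3\,\nu.$$
The term $1$ corresponds to the representation $\Theta$ of [L4], the sum of all nontrivial irreducible representations. The other term gives the principal series representations which are added to $\Theta$ there, and the discrete series representations which are subtracted from it.
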